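# The Keller–Segel particle system converges at every mass and explodes at the blow-up time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ Brownian particles with attractive logarithmic interaction, without cutoff, on $\mathbb R^d$ or $\mathbb T^d$. In the plane this is the Keller–Segel particle system. We prove the mean-field limit at every temperature, on the whole lifespan of the limiting equation, assuming only weak convergence of the initial empirical measures. We also prove that the explosion time of the particles converges to the blow-up time of the equation. Before blow-up the convergence has rate $N^{-1/2+\varepsilon}$, with Gaussian concentration. On $\mathbb T^2$ it is uniform in time in the whole subcritical range, for arbitrary atomless data. Near the uniform state it lasts for exponentially long times up to the linear stability threshold.

## 1. Introduction

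### 1.1 Setting

Let $\mathbb D$ be $\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with $d\ge1$. Let $\mathcal P$ be the set of probability measures on $\mathbb D$, with the weak topology. Let $g$ be $-\log|x|$ or its mean-zero periodization, and put $K=\beta\nabla g$ with $\beta>0$. We consider

$$dX^i_t=\frac1N\sum_{j\ne i}K(X^i_t-X^j_t)\,dt+\sqrt2\,dB^i_t,\qquad \mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t},\tag{1}$$

and its expected limit

$$\partial_t\mu=\Delta\mu-\operatorname{div}(\mu\,K*\mu).\tag{2}$$

Up to a linear time change, this is the attractive log gas of Chodron de Courcel, Rosenzweig and Serfaty [CRS]. In the plane, $2\pi\beta\mu$ solves the Keller–Segel equation with mass $2\pi\beta$. The critical value is $\beta=2d$, which corresponds to mass $8\pi$ in the plane. The critical fraction of the total mass is
$$m_c=2d/\beta .$$

The particles collide, and the drift in (1) need not be integrable in time. We therefore use the symmetrized formulation. Put $H_\phi(x,x)=0$ and
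$$H_\phi(x,y)=\tfrac12(\nabla\phi(x)-\nabla\phi(y))\cdot K(x-y),\qquad \mathcal A(\mu,\phi)=\langle\mu,\Delta\phi\rangle+\iint H_\phi\,d\mu\,d\mu .$$
Note that $|H_\phi|\le C\|\nabla^2\phi\|_\infty$.

**Definition.** Let $\mu^N_t$ be a continuous adapted process of empirical measures of $N$ points. Its *explosion time* $\zeta_N$ is the first time at which it has an atom of mass at least $m_c$. We call $\mu^N$ a *particle system* if the following hold.

- It is constant after $\zeta_N$, and the $N$ points are distinct for almost every $t<\zeta_N$.
- For each $\phi\in C_c^\infty$, the process $\langle\mu_t^N,\phi\rangle-\int_0^{t\wedge\zeta_N}\mathcal A(\mu^N_s,\phi)\,ds$ is a martingale with bracket $\frac2N\int_0^{t\wedge\zeta_N}\langle\mu^N_s,|\nabla\phi|^2\rangle\,ds$.

The martingale property is Itô's formula for weak solutions of (1). For the planar Dirichlet-form process of [FT], whose lifetime is $\zeta_N$, it is Fukushima's decomposition. The Appendix constructs a particle system for every $d,\beta,N$ and every initial configuration. Our results hold for all particle systems.

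A *regular solution* on $[0,T)$ is a continuous curve in $\mathcal P$ that is a smooth positive solution of (2) for $t>0$, with $t^{d/2}\|\mu_t\|_\infty$ bounded on $(0,T']$ for each $T'<T$. Call $\mu_0\in\mathcal P$ *admissible* if it has no atoms, or if $\mathbb D=\mathbb R^2$ and all its atoms have mass less than $m_c$. An admissible datum has a unique maximal regular solution $\mu_t$, with lifespan $T^*\in(0,\infty]$. If $T^*<\infty$, the weak limit $\mu_{T^*}$ exists. These facts are justified in Sections 2 and 6.

### 1.2 Previous results

- Fournier and Jourdain [FJ] proved convergence along subsequences in the plane for $\beta<1$. Tardy [T1] extended this to $\beta\le4$. The limits are weak measure solutions, whose uniqueness is left open in [T1].
- Bresch, Jabin and Wang [BJW] proved a quantitative limit on the torus for $\beta<2d$, locally in time. They assume a regular positive solution and initial laws close to a product in relative entropy.
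- The paper [CRS] obtained a uniform-in-time rate for $\beta$ below a threshold of unknown value, under a restriction on $\|\log\mu_0\|_\infty$. It also identified the stability threshold $\beta_s=2\pi^{d/2}/\Gamma(d/2)$ of the uniform state. Sharp equilibrium partition function bounds in the subcritical regime appear in [DGR].
- In the supercritical plane, Fournier and Tardy [FT] constructed the process and described its explosion at fixed $N$. Tardy [T2] proved uniqueness in law.

Convergence is also known for systems with an $N$-dependent smoothing of the interaction, for example [ORT]. To our knowledge, no mean-field limit for (1) itself was known for any $\beta>2d$, even for short times, and the asymptotics of $\zeta_N$ were unknown.

### 1.3 Results

Write $\hat\nu(\xi)=\int e^{-i\xi\cdot x}d\nu$. Let $d\xi$ denote Plancherel measure: $(2\pi)^{-d}$ times Lebesgue measure on $\mathbb R^d$, or counting measure on $2\pi\mathbb Z^d$. Fix any $\alpha\in(0,1)$ and set
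$$\|\nu\|^2=\int_{\xi\ne0}|\hat\nu(\xi)|^2\,|\xi|^{1-d}(1+|\xi|)^{\alpha-3}\,d\xi .$$
The weight is integrable, so $\|\mu-\mu'\|$ is a bounded metric for the weak topology on $\mathcal P$. It controls the $H^{-(d+2-\alpha)/2}$ norm, and is equivalent to it on the torus.

**Theorem 1 (mean-field limit and explosion time).** Let $\beta>0$ be arbitrary and let $\mu_0$ be admissible. Suppose $\mu^N_0\to\mu_0$ weakly in probability. Then, in probability,
$$\zeta_N\to T^*\quad\text{in }[0,\infty],\qquad\quad \sup_{t\le T}\|\mu^N_t-\mu_{t\wedge T^*}\|\to0\quad\text{for every }T<\infty .$$

In particular, when $T^*<\infty$, the configuration at explosion converges to the blow-up profile $\mu_{T^*}$. No moment, entropy, energy or independence assumption is made.

In the next two theorems $\mu_0^N$ is deterministic, and
$$e_N=\|\mu^N_0-\mu_0\|^2+N^{\alpha-1}.$$
For random data the statements hold conditionally on time $0$. For independent samples from $\mu_0$ we have $\mathbb E\,e_N\le CN^{\alpha-1}$.

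**Theorem 2 (rate).** Let $\beta>0$, let $\mu_0$ be atomless, and let $T<T^*$. There are $c,C>0$, independent of $N$ and of the particle system, such that for $z\ge0$ with $e_N+z\le c$,
$$\mathbb P\Big(\zeta_N\le T\ \text{ or }\ \sup_{t\le T}\|\mu^N_t-\mu_t\|^2>C(e_N+z)\Big)\le e^{-Nz}.$$
Consequently $\mathbb E\sup_{t\le T}\|\mu_t^N-\mu_t\|^2\le Ce_N$.

**Theorem 3 (long times).** Let $\mathbb D=\mathbb T^d$ and $\beta<\beta_s$, and let $\mu_0$ be atomless.

**(a)** Suppose $T^*=\infty$ and $\mu_t\to1$ weakly. Then
$$\sup_{t\le e^{cN}}\mathbb E\|\mu^N_t-\mu_t\|^2\le Ce_N,$$
and $\mathbb P(\zeta_N\le e^{cN})\le Ce^{-cN}$ whenever $e_N\le c$.

**(b)** Suppose that $\beta<2d$, and that $1$ is the only smooth solution of $\mu=e^{\beta g*\mu}/\int e^{\beta g*\mu}$. Then
$$\sup_{t\ge0}\mathbb E\|\mu^N_t-\mu_t\|^2\le Ce_N .$$
Moreover $\mathbb E\|\mu^N_t-1\|^2\le C(e^{-ct}+N^{\alpha-1})$, uniformly over all initial configurations.

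On $\mathbb T^2$ we have $\beta_s=2\pi$, and the uniqueness hypothesis holds for $\beta\le4$ ([LL]; see [CRS, §2.1]). So (b) covers the whole subcritical range $\beta<4$ and all atomless data. The hypothesis of (a) holds when $\|\mu_0-1\|_{L^2}$ is small [CRS, Theorem 1]. So (a) also applies in the range $4<\beta<2\pi$, where the free energy is unbounded below.

**Corollary 4 (fluctuations).** Let $\mathbb D=\mathbb T^d$, $\beta>0$ and $T<T^*$. Let the initial points be independent with smooth law $\mu_0$. For smooth $\varphi_T$, let $\varphi_t$ solve the backward equation $\partial_t\varphi+\Delta\varphi+2\int H_\varphi(\cdot,y)\,d\mu_t(y)=0$. Then $\sqrt N\langle\mu^N_T-\mu_T,\varphi_T\rangle$ converges in law to a centred Gaussian with variance
$$\operatorname{Var}_{\mu_0}(\varphi_0)+2\int_0^T\langle\mu_t,|\nabla\varphi_t|^2\rangle\,dt .$$

Our estimates concern the empirical measure in a weak norm. We do not prove relative entropy bounds, and we do not treat continuation after explosion.

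### 1.4 Method

The proof has two main ingredients.

The first is a stability estimate in the norm $\|\cdot\|$ (Proposition 8). Diffusion absorbs the interaction as soon as both measures give small mass to all balls of one fixed radius. By positivity, smallness at one scale implies smallness at all finer scales, so this condition holds on a weak neighbourhood of the solution. Coercivity of the free energy, which requires $\beta<2d$, plays no role.

The second is that a solution cannot be continued from an atom of mass at least $m_c$ that has other mass arbitrarily close to it (Proposition 12). The delicate case is mass exactly $m_c$. This gives the upper bound on $\zeta_N$.

We borrow several ideas. Negative Sobolev norms are classical in fluctuation theory [FM], and a different multiscale metric is used for singular mean-field limits in [NS]. Our frequency splitting is Bony's paraproduct decomposition. Generalized solutions are a variant of the solutions with diagonal defect of [Pou, DS]. Lemma 10 localizes Wei's monotonicity formula [Wei]. In dimension two, concentration of at least the critical mass at blow-up goes back to Senba and Suzuki [SS]; see also [BZ].

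## 2. Preliminaries

Constants may always depend on $d,\beta,\alpha$. Let $\psi_r(x)=e^{-|x|^2/r^2}$, periodized on the torus, so that $\hat\psi_r(\xi)=\pi^{d/2}r^de^{-r^2|\xi|^2/4}$. Define
$$\Theta_r(\mu)=\sup_a\,\psi_r*\mu(a).$$
As $r\downarrow0$, this decreases to the mass of the largest atom of $\mu$. Also $|\Theta_r(\mu)-\Theta_r(\mu')|\le C_r\|\mu-\mu'\|$. By Dini's theorem, $\Theta_r\to0$ uniformly on compact sets of atomless measures.

Define $\overline{\mathcal A}$ like $\mathcal A$, but with $H_\phi$ extended to the diagonal by its upper limit. Define $\underline{\mathcal A}$ using the lower limit. As functions of $\mu$, these are respectively upper and lower semicontinuous.

A *generalized solution* is a continuous curve in $\mathcal P$ such that, for all $\phi\in C_c^\infty$ and $s<t$,
$$\int_s^t\underline{\mathcal A}(\mu_\tau,\phi)\,d\tau\le\langle\mu_t-\mu_s,\phi\rangle\le\int_s^t\overline{\mathcal A}(\mu_\tau,\phi)\,d\tau .\tag{3}$$
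By approximation, (3) and the martingale property both extend to $\phi\in C_b^2$. Regular solutions are generalized solutions, and (3) implies
$$|\langle\mu_t-\mu_s,\phi\rangle|\le C\|\nabla^2\phi\|_\infty|t-s|.\tag{4}$$
Hence $\mu_{T^*}$ exists when $T^*<\infty$. Applying (4) to cutoffs $\phi(x/R)$ shows that it has mass one.

Theorem 1 will follow from a deterministic statement.

**Theorem 5.** Let $\mu_0$ be admissible, and let $\mu'$ be a generalized solution on $[0,T]$ with datum $\mu_0$. Then $T\le T^*$ and $\mu'=\mu$ on $[0,T]$.

We need the standard local theory.

**Lemma 6.** There is $\delta_1>0$ with the following property. If $r\le1$ and $\Theta_r(\mu_0)\le\delta_1$, there is a regular solution on $[0,r^2]$ satisfying $\|\nabla^k\mu_t\|_\infty\le C_kt^{-(d+k)/2}$ for all $k\geq 0$.

*Proof.* This is Kato's scheme, as in [BM, Theorem 1] and [CRS, §3]. Let $p=2d/(2d-1)$. Interpolation between $L^1$ and $L^\infty$ gives $t^{1/4}\|e^{t\Delta}\mu_0\|_p\le C\delta_1^{1/(2d)}$ for $t\le r^2$.

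We have $\|K*f\|_{2d}\le C\|f\|_p$, by Hardy–Littlewood–Sobolev, or by boundedness of the Hilbert transform if $d=1$. Also $\|\nabla e^{t\Delta}\|_{L^1\to L^p}\le Ct^{-3/4}$. So Duhamel's map is a contraction on a small ball for the norm $\sup_t t^{1/4}\|\mu_t\|_p$.

Iterating Duhamel's formula on $[t/2,t]$ gives the higher bounds. Positivity follows from the maximum principle, after approximating $\mu_0$ by $e^{s\Delta}\mu_0$. ∎

For data with atoms we use a theorem of Bedrossian and Masmoudi [BM, Theorems 1 and 2]. *If $\mathbb D=\mathbb R^2$ and all atoms of $\mu_0$ have mass less than $m_c$, there is a unique local weakly continuous solution of Duhamel's formula with $\sup_t t^{1/4}\|\mu_t\|_{4/3}<\infty$. It is a regular solution.* Conversely, every regular solution belongs to this class, by interpolation.

**Lemma 7.** Suppose $\mu^N_0$ converges in law in $\mathcal P$ as $N\to\infty$. Along a subsequence, $(\mu^N,\zeta_N)$ converges in law in $C([0,\infty),\mathcal P)\times[0,\infty]$ to some $(\mu',\zeta)$. Almost surely, $\mu'$ is a generalized solution up to time $\zeta$ and is constant afterwards. If $\zeta<\infty$, then $\mu'_\zeta$ has an atom of mass at least $m_c$.

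*Proof.* The increments of $\langle\mu^N_t,\phi\rangle$ consist of a part obeying (4) and a martingale with bracket $O(t/N)$. This gives tightness for paths of subprobability measures with the vague topology. Limits satisfy (4), so they lose no mass, and the convergence holds in $\mathcal P$.

Since the points are distinct, $|\overline{\mathcal A}-\mathcal A|(\mu^N_t,\phi)\le C_\phi/N$ for almost every $t<\zeta_N$. The same holds for $\underline{\mathcal A}$. Skorokhod's representation, semicontinuity and Fatou's lemma now give (3) for a countable dense set of $\phi$, and hence for all $\phi$. The last assertion holds because the condition "$\Theta_r\ge m_c$ for all $r$" is closed. ∎

## 3. The stability estimate

Let $\lambda\ge1$ and $0<\epsilon\le1/\lambda$. Set $w(0)=0$ and
$$w(\xi)=|\xi|^{1-d}(\lambda+|\xi|)^{\alpha-3}(1+\epsilon|\xi|)^{-2}.$$
For $\mu,\mu'\in\mathcal P$ and $\nu=\mu'-\mu$, define
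$$E=\int w|\hat\nu|^2d\xi,\qquad D=\int|\xi|^2w|\hat\nu|^2d\xi,\qquad \hat\phi=w\hat\nu .$$
Direct integration gives
$$\int w\,d\xi\le C,\qquad\int|\xi|^2w\,d\xi\le C\epsilon^{-\alpha},\qquad E\le\|\nu\|^2\le C_\lambda(E+\epsilon^{2-\alpha}).\tag{5}$$
For the last inequality, split at $|\xi|=1/\epsilon$ and use $|\hat\nu|\le2$. In particular $\phi\in C^2_b$ and $\|\nabla\phi\|_\infty^2\le CD$.

**Proposition 8.** Let $\mu$ have a bounded density. Let $Q$ be either $\mathcal A(\mu',\phi)-\mathcal A(\mu,\phi)$ or $\overline{\mathcal A}(\mu',\phi)-\mathcal A(\mu,\phi)$.

**(a)** There is $\delta_0\in(0,\min(1,m_c))$, depending only on $d,\beta,\alpha$, such that if $\Theta_{1/\lambda}(\mu)\le\delta_0$ and $\Theta_{1/\lambda}(\mu')\le\delta_0$, then
$$2Q\le-D+\lambda^2E+\epsilon^{1-\alpha}\|\mu\|_\infty^{1/d}.$$

**(b)** Let $\mathbb D=\mathbb T^d$, $\beta<\beta_s$, $\lambda=1$ and $\kappa=(1-\beta/\beta_s)/2$. There is $b>0$, independent of $\epsilon$, such that if $\|\mu-1\|\le b$ and $\|\mu'-1\|\le b$, then
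$$2Q\le-2\kappa D+\epsilon^{1-\alpha}\|\mu\|_\infty^{1/d}.$$

*Proof.* The Laplacian contributes $-D$ to $Q$. We must bound the interaction.

**Step 1: dyadic quantities.** For $R\in2^{\mathbb Z}$ let $A_R=\{R\le|\xi|<2R\}$. On the torus, place $\xi=0$ in the otherwise empty shell $A_1$. In both settings $A_R$ has measure at most $CR^d$. Define
$$n_R=R^{-d/2}\|\hat\nu\|_{L^2(A_R)},\qquad p_R=R^{-d/2}\big\||\hat\mu|+|\hat\mu'|\big\|_{L^2(A_R)},\qquad\theta_R=\frac R{\lambda+R},$$
$$h_R=\frac{R^{1/2}(\lambda+R)^{(\alpha-1)/2}}{1+\epsilon R},\qquad a_R=h_Rn_R,\qquad\delta=\sup_R\theta_R^{1/2}p_R .$$
On $A_R\setminus\{0\}$ we have $w\asymp R^{-d}(\lambda+R)^{-2}h_R^2$. Therefore
$$S:=\sum_Ra_R^2\asymp D+\lambda^2E .$$
For $L\le R$,
$$\frac{h_L}{(1+\epsilon R)h_R}\le\Big(\frac LR\Big)^{\alpha/2},\qquad\frac{h_R}{h_L}\le\Big(\frac RL\Big)^{1/2}.\tag{6}$$

For any probability measure $\pi$, and any $R>0$ (with $R\geq1$ on the torus), Plancherel gives
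$$R^{-d}\int_{|\xi|\le2R}|\hat\pi|^2d\xi\le C\iint\psi_{1/R}(x-y)\,d\pi\,d\pi\le C\,\Theta_{1/R}(\pi).\tag{7}$$
Under the hypothesis of (a), this yields $p_R^2\le C\delta_0$ for $R\ge\lambda$. For $R<\lambda$ it yields
$$p_R^2\le C\min\big(1,(\lambda/R)^d\delta_0\big)\le C(\lambda/R)\,\delta_0^{1/d}.$$
Hence $\delta\le C\delta_0^{1/(2d)}$.

**Step 2: splitting the force.** We have $K=\beta\int_0^\infty\nabla\psi_r\,\frac{dr}r$. Put
$$K^\epsilon=\beta\int_\epsilon^\infty\nabla\psi_r\,\frac{dr}r,$$
and define $H^\epsilon_\phi$ using $K^\epsilon$ in place of $K$. The difference $K-K^\epsilon$ is $-\beta x|x|^{-2}e^{-|x|^2/\epsilon^2}$, or its periodization. So, with either convention on the diagonal,
$$|H_\phi-H^\epsilon_\phi|(x,y)\le\tfrac\beta2\|\nabla^2\phi\|_\infty\,\psi_\epsilon(x-y).\tag{8}$$
Moreover $\hat K^\epsilon(\xi)=i\beta c_d\,\xi|\xi|^{-d}\chi(\epsilon|\xi|)$, where $c_d=(2\pi)^d/\beta_s$ and
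$$\chi(t)=\int_t^\infty s^{d-1}e^{-s^2/4}ds\Big/\int_0^\infty s^{d-1}e^{-s^2/4}ds\in[0,1].$$
As a function on $\mathbb R^d\setminus\{0\}$, this symbol is odd and satisfies
$$|\nabla^j\hat K^\epsilon(\xi)|\le C|\xi|^{1-d-j}(1+\epsilon|\xi|)^{-2},\qquad j=0,1.\tag{9}$$

**Step 3: short range.** Since $n_R\le p_R$,
$$\|\nabla^2\phi\|_\infty\le C\sum_R\theta_R^2h_R^2n_R\le C\delta\sum_Rh_R^2\le C\delta\epsilon^{-\alpha}.$$
Let $P(\pi)=\iint\psi_\epsilon(x-y)\,d\pi\,d\pi=\int\hat\psi_\epsilon|\hat\pi|^2d\xi$. Then $P(\mu')\le2P(\mu)+2P(\nu)$, and
$$P(\mu)\le C\min(1,\epsilon^d\|\mu\|_\infty)\le C\epsilon\|\mu\|_\infty^{1/d}.$$
Since $\lambda+|\xi|\le(1+\epsilon|\xi|)/\epsilon$, we have $\hat\psi_\epsilon\le C\epsilon^\alpha(\lambda+|\xi|)^2w$ for $\xi\ne0$. Thus $P(\nu)\le C\epsilon^\alpha S$. By (8), replacing $H_\phi$ by $H_\phi^\epsilon$ changes $Q$ by at most
$$C\delta\big(S+\epsilon^{1-\alpha}\|\mu\|_\infty^{1/d}\big).\tag{10}$$

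**Step 4: long range.** Put $\rho=\mu+\mu'$. By symmetry, the remaining interaction term is $\iint H^\epsilon_\phi\,d\rho\,d\nu$. Writing $\sigma=\xi+\eta$, its modulus is at most
$$\iint w(\sigma)\,m(\xi,\eta)\,|\hat\nu(\sigma)|\,|\hat\rho(\xi)|\,|\hat\nu(\eta)|\,d\xi\,d\eta,\qquad m=|\sigma|\,|\hat K^\epsilon(\xi)+\hat K^\epsilon(\eta)| .$$
Restrict $\sigma,\xi,\eta$ to dyadic shells. Call the smallest index $L$. The other two indices, $R$ and $R'$, are within a factor $2$ of each other.

Apply Young's inequality, with the lowest-frequency factor in $L^1$ and the other two in $L^2$. The integral of the three Fourier transforms is then at most $CL^dR^d$ times the product of the corresponding numbers $n,p,n$. There are three cases.

*Case 1: $\sigma\in A_L$, $\eta\in A_R$, $\xi\in A_{R'}$.* We have $m\le CL^2R^{-d}(1+\epsilon R)^{-1}$. For $L\le R/16$ this follows from oddness and the mean value theorem. Otherwise it follows from (9) with $j=0$. By (6), the contribution is at most
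$$C\theta_L^2\,p_{R'}\frac{h_L}{(1+\epsilon R)h_R}\,a_La_R\le C\delta\,(L/R)^{\alpha/2}a_La_R .$$

*Case 2: $\xi\in A_L$, $\sigma\in A_R$, $\eta\in A_{R'}$.* Here $m\le CRL^{1-d}$. Since $\lambda+R\ge\sqrt{R(\lambda+L)}$, the contribution is at most
$$C\frac{LR}{(\lambda+R)^2}\,p_L\,a_Ra_{R'}\le C\delta\,(L/R)^{1/2}a_Ra_{R'} .$$

*Case 3: $\eta\in A_L$, $\sigma\in A_R$, $\xi\in A_{R'}$.* Again $m\le CRL^{1-d}$. By (6), the contribution is at most
$$C\theta_R^2\,p_{R'}\frac LR\,\frac{h_R}{h_L}\,a_La_R\le C\delta\,(L/R)^{1/2}a_La_R .$$

Summing over $L\le R$ gives $C\delta S$. Together with (10),
$$Q\le-D+C\delta\big(D+\lambda^2E+\epsilon^{1-\alpha}\|\mu\|_\infty^{1/d}\big).$$
This proves (a) when $\delta_0$ is small.

**Step 5: proof of (b).** We compute the contribution of the mode $\hat\rho(0)=2$ exactly. It is
$$\int\nabla\phi\cdot K^\epsilon*\nu\,dx=\beta c_d\sum_{\xi\ne0}|\xi|^{2-d}\chi(\epsilon|\xi|)\,w|\hat\nu|^2\le\frac\beta{\beta_s}D .$$
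All other terms obey the bounds above with $\delta$ replaced by $\sup_{R\ge2}p_R$. This supremum tends to $0$ as $\mu,\mu'\to1$. Indeed, (7) controls all shells with $R\ge R_0$, because $\Theta_{1/R_0}(1)=\pi^{d/2}R_0^{-d}$, and the remaining shells contain finitely many nonzero modes. Finally, $E\le D$ on the torus. ∎

## 4. Proofs of Theorem 2 and Corollary 4

Take $\epsilon=1/N$, and define $E_t,D_t,\phi_t,Q_t$ from $\nu_t=\mu^N_t-\mu_t$. Apply Itô's formula to $|\hat\nu_t(\xi)|^2$ and integrate against $w$. The stochastic Fubini theorem applies by (5). Before $\zeta_N$ we obtain
$$dE_t=2Q_t\,dt+\frac2N\Big(\int|\xi|^2w\,d\xi\Big)dt+dM_t,\qquad\frac{d\langle M\rangle_t}{dt}=\frac8N\langle\mu^N_t,|\nabla\phi_t|^2\rangle\le\frac{C_0}ND_t .\tag{11}$$
The second drift term is at most $CN^{\alpha-1}$.

*Proof of Theorem 2.* Choose $\lambda$ so that $\Theta_{1/\lambda}(\mu_t)\le\delta_0/2$ on $[0,T]$. Choose $c_0$ so that $\|\nu_t\|\le c_0$ implies $\Theta_{1/\lambda}(\mu^N_t)\le\delta_0$. Let $\tau$ be the first time at which $\|\nu_t\|\ge c_0$.

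If $c$ is small, then $N\ge\lambda$ and $\tau>0$. Since $\delta_0<m_c$, we have $\zeta_N>\tau\wedge T$. Also $\|\mu_t\|_\infty^{1/d}\le Ct^{-1/2}$, which is integrable. So (11) and Proposition 8(a) give, for $t\le\tau\wedge T$,
$$e^{-\lambda^2t}E_t+\int_0^te^{-\lambda^2s}D_s\,ds\le Ce_N+\tilde M_t,\qquad\tilde M_t=\int_0^te^{-\lambda^2s}dM_s .\tag{12}$$

The integral on the left is at least $(N/C_0)\langle\tilde M\rangle_t$. By the exponential martingale inequality,
$$\mathbb P\Big(\sup_{t\le\tau\wedge T}\big(\tilde M_t-\tfrac N{C_0}\langle\tilde M\rangle_t\big)>\tfrac12C_0z\Big)\le e^{-Nz}.$$
Outside this event, (5) and (12) give $\sup_{t\le\tau\wedge T}\|\nu_t\|^2\le C(e_N+z)$. For small $c$ this is less than $c_0^2$, so $\tau>T$.

The bound in expectation follows by integrating in $z$, since $\|\nu_t\|$ is bounded. ∎

*Proof of Corollary 4.* The lower-order term in the backward equation is $\nabla\varphi\cdot K*\mu-K*(\mu\nabla\varphi)$. It is bounded from $H^{k+1}$ to $H^k$ for every $k$, so $\varphi$ is smooth.

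Take $\alpha<1/2$. We have $\mathbb P(\tau>T)\to1$, and on that event
$$\langle\nu_T,\varphi_T\rangle=\langle\nu_0,\varphi_0\rangle+M'_T+\int_0^T\!\!\iint H_{\varphi_t}\,d\nu_t\,d\nu_t\,dt .$$
Here $M'$ is a continuous martingale, and $N\langle M'\rangle_T\to2\int_0^T\langle\mu_t,|\nabla\varphi_t|^2\rangle\,dt$ in probability.

For nonzero $\xi$, $\eta$ and $\sigma=\xi+\eta$, (9) gives
$$|\hat K^\epsilon(\xi)+\hat K^\epsilon(\eta)|\le C_\lambda|\sigma|^{d+2}|\xi||\eta|\sqrt{w(\xi)w(\eta)} .$$
To see this, use the mean value theorem when $|\xi|\ge2|\sigma|$, and boundedness of $\hat K^\epsilon$ otherwise. Combining it with Cauchy–Schwarz, (8) and the bounds on $P$ in Step 3, we get
$$\Big|\iint H_{\varphi_t}\,d\nu_t\,d\nu_t\Big|\le C(D_t+1/N).$$

By (12), $\mathbb E\int_0^{\tau\wedge T}D_t\,dt\le CN^{\alpha-1}=o(N^{-1/2})$. So the quadratic term is negligible. The classical central limit theorem applies to the first term, and the martingale central limit theorem applies to the second, conditionally on time $0$. ∎

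## 5. Concentration of mass

### 5.1 Gaussian test functions

For $x\ne y$ in $\mathbb R^d$, write $u=|x|^2$ and $v=|y|^2$, and define
$$\Lambda(x,y)=\frac{(e^{-u}x-e^{-v}y)\cdot(x-y)}{|x-y|^2},\qquad G(u,v)=\int_0^1e^{-su-(1-s)v}ds=\frac{e^{-u}-e^{-v}}{v-u}.$$
Put $\gamma(v)=G(0,v)-\frac12e^{-v}$, so that $|\gamma(v)|\le C/(1+v)$.

**Lemma 9.** Suppose $u\le v$, and let $q=(1+v-u)^{-1/2}$. Then

1. $\Lambda\le\frac12(e^{-u}+e^{-v})$;
2. $|\Lambda|\le C(1+u)e^{-u}q\le C(1+v)^{-1/2}$;
3. $\Lambda\ge e^{-u-v}-\big(e^{-u}\gamma(v)+e^{-v}\gamma(u)\big)\,x\cdot y-Cue^{-u}\min(v,1)\,q$.

By continuity, the same bounds hold for the upper and lower limits of $\Lambda$ on the diagonal.

*Proof.* Decomposing $e^{-u}x-e^{-v}y$ along $x-y$ and $x+y$ gives
$$\Lambda=\frac{e^{-u}+e^{-v}}2-\frac G2\,\frac{(v-u)^2}{|x-y|^2},\qquad\frac{(v-u)^2}{|x-y|^2}\le|x+y|^2,\qquad0<G\le2e^{-u}q^2 .$$
This proves (1), and it proves (2) when $v-u\le1$.

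When $v-u>1$, use $|x-y|\ge(v-u)/(2\sqrt v)$ and $v\le(1+u)(v-u)$. These give
$$|\Lambda|\le\frac{Ce^{-u}\sqrt{1+u}}{|x-y|}\le\frac{C(1+u)e^{-u}}{\sqrt{v-u}} .$$
The last inequality in (2) follows from $1+v\le(1+u)q^{-2}$.

For (3), the first display gives $\Lambda\ge e^{-v}-uG-G\,x\cdot y$. Define
$$F_1=e^{-v}-uG-e^{-u-v},\qquad F_2=G-e^{-u}\gamma(v)-e^{-v}\gamma(u).$$
Both functions are smooth and vanish when $u=0$ or $v=0$. It suffices to show that
$$|F_1|+\sqrt{uv}\,|F_2|\le Cue^{-u}\min(v,1)\,q .$$

- If $v\le2$, then $|F_1|+|F_2|\le Cuv$.
- If $u\le1$ and $v\ge2$, then $|F_1|\le Cu/v$. Since $|\partial_uG|\le G$, also $|\partial_uF_2|\le C/v$, and so $|F_2|\le Cu/v$.
- If $1\le u\le v$, then $|F_1|\le Cue^{-u}q^2$, $|F_2|\le Ce^{-u}q^2$, and $\sqrt{uv}\le u/q$.

Each case gives the required bound. ∎

Fix $a\in\mathbb D$ and $r\le1$, and let $\psi=\psi_r(\cdot-a)$. In integrals against $\mu$ we write points as $a+rx$ and $a+ry$. On the torus we take $rx,ry\in[-\frac12,\frac12)^d$. Then
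$$r^2\mathcal A(\mu,\psi)=\int(4u-2d)e^{-u}d\mu+\beta\iint\Lambda\,d\mu\,d\mu-2r\int e^{-u}x\cdot V(rx)\,d\mu+O(e^{-c/r^2}),\tag{13}$$
where $\|V\|_{C^1}\le C$. The same formula holds for $\overline{\mathcal A}$ and $\underline{\mathcal A}$, with the corresponding diagonal values of $\Lambda$.

On $\mathbb R^d$, (13) is exact with $V=0$. On the torus, the periodic images of the Gaussian contribute $O(e^{-c/r^2})$. So do pairs of points that are both at distance at least $1/8$ from $a$. For every other pair, $z=r(x-y)$ lies in $[-\frac58,\frac58]^d$. On that cube, $K(z)+\beta z/|z|^2$ agrees with an odd function $k\in C_c^\infty(\mathbb R^d)$. We take $V(z)=\int k(z-ry)\,d\mu$.

Below, differential inequalities concern Lipschitz functions of time and hold almost everywhere. They follow from (3) and semicontinuity.

### 5.2 Subcritical mass spreads out

**Lemma 10.** Let $\mu$ be a generalized solution on $[0,t]$, with $0<t\le1/8$. Suppose $\mu_s(B(a,\ell))\le m<m_c$ for all $s\le t$. Then
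$$\psi_r*\mu_t(a)\le C(r/\sqrt t)^{\vartheta}\qquad\text{for }r\le1/2,$$
where $C,\vartheta>0$ depend only on $d,\beta,m,\ell$.

*Proof.* Let $r_s^2=r^2+4(t-s)$ and $J(s)=\psi_{r_s}*\mu_s(a)$. Then $(\partial_s+\Delta)\psi_{r_s}=-2d\,r_s^{-2}\psi_{r_s}$. In (13), use Lemma 9(1) for pairs inside $B(a,\ell)$, and Lemma 9(2) for all other pairs. This gives
$$J'\le-(2d-\beta m)r_s^{-2}J+C/r_s .$$
With $2\vartheta=\min(1,2d-\beta m)$, we get $(r_s^{-\vartheta}J)'\le Cr_s^{-1-\vartheta}$. The integral of the right side over $[0,t]$ is bounded. Hence $J(t)\le C(r/r_0)^\vartheta$, and $r_0\ge2\sqrt t$. ∎

### 5.3 The blow-up profile has full support

**Lemma 11.** Let $\mu$ be a regular solution on $[0,T)$, with $T<\infty$. Then its weak limit $\mu_T$ has full support.

*Proof.* Suppose $\mu_T(\overline B(a,2\ell))=0$ for some small $\ell$. Given $\omega>0$, we have $\mu_t(\overline B(a,2\ell))\le\omega$ on $[t_0,T]$ whenever $t_0$ is close enough to $T$.

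Let $J(t)=\psi_r*\mu_t(a)$. For $|rx|\le\ell$ we have $\int_{v\ge u}q\,d\mu_t(y)\le\omega+r/\ell$. So (13) and Lemma 9(2) give, for small $\omega$ and $r$,
$$r^2J'\ge\int\big(4u-2d-C(\omega+r/\ell)(1+u)\big)e^{-u}d\mu_t-Ce^{-c/r^2}\ge-(2d+1)J-Ce^{-c/r^2}.$$
Also $J(T)\le Ce^{-c/r^2}$. Here $c>0$ depends on $\ell$ but not on $t_0$. Grönwall's lemma gives
$$J(t_0)\le C\exp\Big(\frac{(2d+1)(T-t_0)-c}{r^2}\Big).$$

Fix $t_0<T$ such that the exponent is negative. Since $\mu_{t_0}$ is continuous and positive, $J(t_0)\ge c'r^d$. This is a contradiction as $r\to0$. ∎

### 5.4 A critical atom cannot be continued

**Proposition 12.** Suppose $\mu_0$ has an atom of mass $m\ge m_c$ at a non-isolated point of its support. Then no generalized solution on an interval $[0,T]$ with $T>0$ starts from $\mu_0$.

*Proof.* Suppose such a solution exists, and place the atom at $0$. Let $\omega<m_c/3$ be a small constant depending only on $d$ and $\beta$. By weak continuity there are $\ell\le1/16$ and $t_0>0$ such that
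$$\mu_t(\overline B(0,4\ell))\le m+\omega,\qquad\mu_t(B(0,\ell))\ge m-\omega\qquad(t\le t_0).\tag{14}$$
For small $r$, consider the Lipschitz function
$$J(t)=\max_{|a|\le2\ell}\psi_r*\mu_t(a).$$
We claim that
$$r^2J'\ge2(J-m)-Ce^{-c/r^2}\qquad\text{whenever }J\ge m,\tag{15}$$
with $c,C>0$ independent of $r$.

Fix a time $t<t_0$ with $J(t)\ge m$, and let $a$ be a maximizer. By (14), $\psi_r*\mu_t\le2\omega+o(1)<m$ on the sphere $|a|=2\ell$. So the maximizer is interior. In the coordinates of (13), this means
$$\int e^{-u}d\mu_t=J+O(e^{-c/r^2}),\qquad\int xe^{-u}d\mu_t=O(e^{-c/r^2}).\tag{16}$$
The lower right derivative of $J$ at $t$ is at least $\underline{\mathcal A}(\mu_t,\psi)$. We bound this using (13) and Lemma 9(3).

The terms containing $x\cdot y$ integrate to $O(e^{-c/r^2})$, by (16) and the boundedness of $y\gamma(v)$. For the term containing $V$, write $V(rx)=V(0)+O(r|x|)$ and use (16) again. That term is $O(r^2)\int ue^{-u}d\mu_t+O(e^{-c/r^2})$.

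It remains to bound the error term of Lemma 9(3). From $J\ge m$ and (14),
$$\int_{B(a,2\ell)}\min(v,1)\,d\mu_t\le2\int_{B(a,2\ell)}(1-e^{-v})\,d\mu_t\le4\omega .$$
Hence, for $|rx|\le\ell$,
$$\int_{v\ge u}\min(v,1)\,q\,d\mu_t(y)\le4\omega+r/\ell .$$
For $|rx|>\ell$, the factor $ue^{-u}$ is exponentially small. Altogether,
$$r^2J'\ge\beta J(J-m_c)+\big(4-C(\omega+r/\ell)\big)\int ue^{-u}d\mu_t-Ce^{-c/r^2}.$$
The constant in the middle term depends only on $d$ and $\beta$. So that term is nonnegative for small $\omega$ and $r$. Since $\beta J\ge2d\ge2$ and $m\ge m_c$, this proves (15).

Choose $s>0$ with $s^2<\min(c,t_0)$. By hypothesis, $c'=\mu_0(B(0,s)\setminus\{0\})$ is positive, and $J(0)\ge m+c'e^{-s^2/r^2}$. Put $Y=J-m-Ce^{-c/r^2}$. For small $r$ we have $Y(0)\ge\frac12c'e^{-s^2/r^2}$. By (15), $Y'\ge2Y/r^2$ as long as $Y\ge0$. Therefore
$$Y(t_0)\ge\tfrac12c'e^{(2t_0-s^2)/r^2}\longrightarrow\infty\qquad(r\to0).$$
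This contradicts the boundedness of $J$. ∎

## 6. Proofs of Theorems 5 and 1

*Proof of Theorem 5.*

**Step 1: uniqueness from atomless data.** Let $\mu$ be a regular solution and $\mu'$ a generalized solution, with the same atomless datum. For some $\lambda$, both satisfy $\Theta_{1/\lambda}\le\delta_0$ on a short time interval. Put $\nu_t=\mu'_t-\mu_t$. Then
$$E_{t+h}-E_t=2\langle\nu_{t+h}-\nu_t,\phi_t\rangle+\int w|\hat\nu_{t+h}-\hat\nu_t|^2d\xi .$$
By (4), $|\hat\nu_{t+h}-\hat\nu_t|\le\min(4,Ch|\xi|^2)$. So $E$ is Lipschitz, and the last integral is $o(h)$ by dominated convergence.

By (3) and Proposition 8(a),
$$E'\le\lambda^2E+C\epsilon^{1-\alpha}t^{-1/2},\qquad E_0=0 .$$
Letting $\epsilon\to0$ gives $\nu=0$ on the short interval. A regular solution is atomless at every positive time. So the argument can be restarted, and the two curves agree on their common interval.

**Step 2: uniqueness from subcritical atoms in the plane.** Choose $r$ with $\Theta_r(\mu_0)<m_c$. By continuity there are $\ell,t_0>0$ and $m<m_c$ such that $\mu'_t(B(a,\ell))\le m$ for all $a$ and all $t\le t_0$.

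By Lemma 10, $\mu'_t$ is atomless for small $t>0$, and $\Theta_{c\sqrt t}(\mu'_t)\le\delta_1$ for a fixed $c>0$. By Step 1, $\mu'$ agrees on $[t,(1+c^2)t]$ with the solution given by Lemma 6. Hence $\mu'$ is smooth for small positive times, with $\|\mu'_t\|_\infty\le C/t$.

The Bedrossian–Masmoudi theorem now gives $\mu'=\mu$ near time $0$, and Step 1 extends the equality. Steps 1 and 2 also show that the maximal regular solution is well defined.

**Step 3: a critical atom forms at $T^*$.** Suppose $T^*<\infty$. If $\mu_{T^*}$ were atomless, then for some $r$ we would have $\Theta_r(\mu_t)\le\delta_1$ for all $t$ near $T^*$. Lemma 6 would then extend the solution. So $\mu_{T^*}$ has an atom at some point $a$.

If its mass were less than $m_c$, then $\mu_t(\overline B(a,\ell))\le m<m_c$ for some $\ell,m$ and all $t$ near $T^*$. Lemma 10 would give $\mu_{T^*}(\{a\})=0$. Hence the atom has mass at least $m_c$.

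**Step 4: no continuation.** By Steps 1 and 2, $\mu'=\mu$ on $[0,T\wedge T^*]$. If $T>T^*$, then $\mu'_{T^*+t}$ is a generalized solution starting from $\mu_{T^*}$. By Step 3 and Lemma 11, this contradicts Proposition 12. ∎

**Remarks.**

1. Step 3 and Lemma 11 show that $T^*=\infty$ when $\beta\le2d$. In the plane this is Wei's theorem [Wei].
2. Steps 1 and 2 use only (4) and the upper bound in (3). They remain valid if the diagonal value in $\overline{\mathcal A}$ is replaced by its positive part. So uniqueness up to $T^*$ also holds for weak measure solutions defined with the convention $K(0)=0$. This settles the uniqueness question left open in [T1].

*Proof of Theorem 1.* Let $(\mu',\zeta)$ be any subsequential limit given by Lemma 7. By Theorem 5, $\zeta\le T^*$ and $\mu'=\mu$ up to time $\zeta$.

If $\zeta<T^*$, then $\mu_\zeta$ would have an atom of mass at least $m_c$. This is impossible, because $\mu_0$ is admissible and $\mu_t$ is smooth for $0<t<T^*$. Thus $\zeta=T^*$ and $\mu'_t=\mu_{t\wedge T^*}$ almost surely. The limit is unique and deterministic, so the whole sequence converges in probability. ∎

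## 7. Proof of Theorem 3

A particle system remains a particle system when it is shifted by a stopping time and conditioned on an event in the past of that time. We use this repeatedly. We may also assume that $N$ is large.

**Step 1: staying near equilibrium.** Decrease $b$ in Proposition 8(b) so that measures within distance $b$ of $1$ have no atom of mass at least $m_c$. Suppose that $\|\mu_t-1\|\le b/2$ and $\|\mu_t\|_\infty\le C$ for all $t\ge0$. Let $\tau$ be the first time at which $\|\nu_t\|\ge b/2$, where $\nu_t=\mu_t^N-\mu_t$.

Take $\lambda=1$ and $\epsilon=1/N$. Before $\tau$ there is no explosion, and (11) gives
$$dE_t\le(-2\kappa D_t+CN^{\alpha-1})\,dt+dM_t .$$
Since $D\ge E$, this and (5) give
$$\mathbb E\big[\|\nu_t\|^2\,1_{t<\tau}\big]\le C\big(e^{-\kappa t}\,\mathbb E\|\nu_0\|^2+N^{\alpha-1}\big).\tag{17}$$

Let $Z=e^{\theta NE}$ with $\theta=2\kappa/C_0$. Before $\tau$, its drift is at most
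$$\theta Z(-\kappa NE+CN^\alpha)\le e^{C'N^\alpha},$$
because the left side is positive only when $NE\le CN^\alpha/\kappa$. By (5), $E_\tau\ge c_1$ for some constant $c_1\in(0,b^2/4]$. Put $b_1=\sqrt{c_1/2}$. If $\|\nu_0\|\le b_1$, optional stopping gives
$$\mathbb P(\tau\le t)\le e^{-\theta c_1N}\big(e^{\theta c_1N/2}+te^{C'N^\alpha}\big)\le(1+t)e^{-cN}.\tag{18}$$

**Step 2: proof of (a).** Since $\mu_t\to1$, Lemma 6 shows that the assumptions on $\mu$ in Step 1 hold from some time $T$ on. If $e_N$ is small, Theorem 2 gives $\zeta_N>T$ and $\|\nu_T\|\le b_1$ with probability at least $1-e^{-cN}$. It also gives $\mathbb E\sup_{t\le T}\|\nu_t\|^2\le Ce_N$. Applying (17) and (18) from time $T$, we obtain
$$\mathbb E\|\nu_t\|^2\le C\big(e_N+(1+t)e^{-cN}\big),\qquad\mathbb P(\zeta_N\le t)\le C(1+t)e^{-cN}.\tag{19}$$
The first bound is trivial when $e_N$ is not small. This proves (a), after decreasing $c$.

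**Step 3: all generalized solutions approach $1$ uniformly.** Assume the hypotheses of (b). Then $m_c>1$, so $\zeta_N=T^*=\infty$. Apply Lemma 10 with $m=1$, followed by Lemma 6 and Theorem 5. Every global generalized solution is then smooth for $t\ge1$, with $C^k$ bounds independent of the solution.

We claim there is $T_1$ such that every such solution satisfies $\|\mu_t-1\|\le b_1/2$ for $t\ge T_1$. If not, time shifts and compactness produce a solution defined for all $t\in\mathbb R$, bounded in every $C^k$, with $\mu_0\ne1$. Such solutions are positive by the strong maximum principle. Along them the free energy
$$\mathcal E(\mu)=\int\mu\log\mu-\frac\beta2\int\mu\,g*\mu$$
is bounded, and
$$\frac d{dt}\mathcal E(\mu_t)=-\int\mu_t\,|\nabla\log\mu_t-K*\mu_t|^2 .$$

Limits of time shifts towards $+\infty$ or $-\infty$ therefore have constant free energy. They solve the stationary equation in (b), so they equal $1$. Thus $\mathcal E(\mu_t)\to0$ at both ends, and by monotonicity it is constant. Hence $\mu_0$ also solves the stationary equation, and $\mu_0=1$. This contradiction proves the claim.

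The same argument works with any positive number in place of $b_1/2$. So $\mu_t\to1$, and (19) applies.

**Step 4: proof of (b).** The space $\mathcal P$ is compact. By Lemma 7 and Step 3, for all large $N$ every particle system satisfies
$$\mathbb P\big(\|\mu^N_{T_1}-1\|\le b_1\big)\ge\tfrac12 .$$
Let $\sigma$ be the first multiple of $T_1$ at which $\|\mu^N_\sigma-1\|\le b_1$. Repeated conditioning gives $\mathbb P(\sigma>t)\le Ce^{-ct}$.

On the event $\{\sigma\le t/2\}$, apply (17) and (18) from time $\sigma$, with reference solution $1$. This gives, for every particle system,
$$\mathbb E\|\mu^N_t-1\|^2\le C\big(e^{-ct}+N^{\alpha-1}+(1+t)e^{-cN}\big).$$
For $t\le N$, the last term is absorbed by $N^{\alpha-1}$. For $t>N$, apply the bound to the system shifted by $t-N$. This proves the second assertion of (b).

Letting $N\to\infty$ and using Theorem 1 gives $\|\mu_t-1\|^2\le Ce^{-ct}$. So $\mathbb E\|\mu^N_t-\mu_t\|^2\le CN^{\alpha-1}$ for $t\ge N$. For $t\le N$ we use (19). ∎

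## Appendix. Existence of particle systems

Fix $N$ and an initial configuration. Solve (1) with $K$ replaced by the smooth kernel $K^\epsilon$ of Section 3. We show that every limit point of the empirical measures as $\epsilon\to0$, stopped at its explosion time, is a particle system.

Since $|H_\phi^\epsilon|\le C\|\nabla^2\phi\|_\infty$, the empirical measures are tight, jointly with their drift and martingale parts. On $\mathbb R^d$, the test function $\sqrt{1+|x|^2}$ prevents escape to infinity. In the limit the martingales have the required brackets. The drift parts are Lipschitz, with derivative $\mathcal A(\mu^N_t,\phi)$ on the open set of times at which the points are distinct. It remains to show that this set has full measure before explosion.

Fix a set $I$ of $k$ indices with $2\le k<m_cN$. Put
$$R=\frac1{2k}\sum_{i,j\in I}|x_i-x_j|^2,\qquad5\gamma=(k-1)\Big(2d-\frac{\beta k}N\Big)>0 .$$
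For small $\ell$, take a smooth cutoff $0\le\Xi\le1$ with bounded derivatives, symmetric within $I$ and within $I^c$. Let it equal $1$ when $R\le\ell^2$ and the two groups are at distance at least $2\ell$. Let it vanish when $R\ge2\ell^2$ or the groups are at distance at most $\ell$.

Let $\mathcal L^\epsilon$ be the generator of the regularized system. By symmetry, $|\nabla_i\Xi-\nabla_j\Xi|\le C|x_i-x_j|$ for $i,j$ in the same group. Hence $|\mathcal L^\epsilon\Xi|\le C$ uniformly in $\epsilon$. On the support of $\Xi$ we have
$$|\nabla R|^2=4R,\qquad\mathcal L^\epsilon R\ge5\gamma-C\sqrt R .$$

Let $f(R)=\int_0^R(1+s/h)^{-\gamma}ds$. Since $Rf''\ge-\gamma f'$,
$$\mathcal L^\epsilon\big(\Xi f(R)\big)\ge\gamma\,\Xi f'(R)-C\sup_{R\le2\ell^2}\big(f+\sqrt R\,f'\big).$$
The supremum tends to $0$ with $h$. Itô's formula therefore gives
$$\sup_{\epsilon\le1}\ \mathbb E\int_0^T1_{\{\Xi>1/2,\ R<h\}}\,dt\longrightarrow0\qquad(h\to0).$$

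The union of these open sets over all $I$ is symmetric in the labels, so the bound passes to the limiting empirical measure. Let $h\to0$ and then $\ell\to0$. The limit spends zero time at configurations that have a multiple point but no atom of mass at least $m_c$. ∎
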